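\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.5cm, centering]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\sprod}[2]{\langle #1, #2 \rangle}
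\newcommand{\sEss}{\sigma_{\mathrm{ess}}}
\newcommand{\sAC}{\sigma_{\mathrm{ac}}}
\newcommand{\sSC}{\sigma_{\mathrm{sc}}}
\newcommand{\ud}{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Ergodic modulations in the Jordan block case]
{Absolutely continuous spectrum for arbitrary ergodic modulations in the Jordan block case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Jacobi matrices of birth--death type, and their analogues on $\ZZ^d$, whose rates grow like $|x|^\kappa$ and are multiplied by a stationary ergodic modulation bounded away from zero and infinity. For periodic modulations on $\ZZ$ this belongs to the Jordan block case of the spectral phase transition. We prove that for $\kappa=2$, in every dimension and for every such modulation, almost surely there is no singular continuous spectrum, the absolutely continuous spectrum is a half-line determined by the homogenized coefficients, and eigenvalues can accumulate only at a discrete set of thresholds. No mixing, regularity, arithmetic or smallness condition is needed. For Jacobi matrices the spectrum inside the half-line is purely absolutely continuous, and the Christoffel--Darboux kernel has logarithmic asymptotics almost everywhere. The exponent is sharp: there is a limit-periodic modulation with no absolutely continuous spectrum for any other $\kappa>0$.
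\end{abstract}

\maketitle

\section{Introduction}
Given $a_n>0$ and $b_n\in\RR$, $n\in\NN_0$, the \emph{Jacobi matrix} $J$ is the closure in $\ell^2(\NN_0)$ of
\[
	(Ju)_n=a_{n-1}u_{n-1}+b_nu_n+a_nu_{n+1},\qquad u_{-1}=0,
\]
defined at first for finitely supported $u$. If $J$ is self-adjoint, the formal solution $(p_n(x))$ of $Jp=xp$ with $p_0=1$ consists of the orthonormal polynomials of its spectral measure. A basic problem is to read off the type of this measure from the parameters.

For unbounded parameters much of what is known concerns the \emph{periodic modulations} of Janas and Naboko \cite{JN}. There $a_n\to\infty$, while the ratios $a_{n-1}/a_n$ and $b_n/a_n$ approach those of a periodic Jacobi matrix. Let $\mathfrak X$ be the monodromy matrix of the latter at energy zero. For self-adjoint $J$, under hypotheses of bounded variation type, the picture is the following.
\begin{enumerate}[I.]
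\item If $|\tr\mathfrak X|<2$, the spectrum is absolutely continuous and fills the line.
\item If $|\tr\mathfrak X|=2$, a phase transition takes place. For $\mathfrak X=\pm\Id$ a gap may open. If $\mathfrak X$ is similar to a Jordan block, the absolutely continuous spectrum is a half-line, the line, or empty.
\item If $|\tr\mathfrak X|>2$, the spectrum is discrete.
\end{enumerate}
The Jordan block case is the most delicate one. It was studied, among others, by Naboko and Simonov \cite{NS} and by Yafaev \cite{Yaf}, and for general periods by \'Swiderski and Trojan \cite{ST1,ST2}, where further references can be found. A recent application is given in \cite{SZ}. One of its main sources is the class of generators of birth--death processes \cite{KM}.

\begin{example}\label{ex:1}
Let $\kappa>0$ and let $\omega,\rho$ be positive sequences on $\ZZ$. The birth rates $(n+1)^\kappa\omega(n)/\rho(n)$ and the death rates $n^\kappa\omega(n-1)/\rho(n)$ lead to
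\begin{equation}\label{eq:jac}
	a_n=\frac{(n+1)^\kappa\omega(n)}{\sqrt{\rho(n)\rho(n+1)}},\qquad
	b_n=-\frac{n^\kappa\omega(n-1)+(n+1)^\kappa\omega(n)}{\rho(n)}.
\end{equation}
If $\omega$ and $\rho$ are periodic, then $\mathfrak X$ is similar to a Jordan block. For periodic $\omega$, $\rho\equiv1$ and $\kappa<2$, it follows from \cite{ST2} that $J$ is purely absolutely continuous on $(-\infty,0)$ and $\sEss(J)=(-\infty,0]$. The exponent $\kappa=2$ lies just outside the scope of that work. For $\omega=\rho\equiv1$ it gives continuous dual Hahn polynomials, with spectrum $(-\infty,-\frac14]$.
\end{example}

The proofs in \cite{ST1,ST2} multiply the transfer matrices over a period and exploit the bounded variation of the products. Nothing of this kind is available without a period, and one may ask whether the absolutely continuous half-line is an effect of periodicity. Without growth, disorder typically destroys absolutely continuous spectrum in one dimension, see the survey \cite{Dam}. In this article we determine the growth rates for which the half-line survives \emph{every} ergodic modulation. There is exactly one, namely $\kappa=2$, and the answer is the same in all dimensions.

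Let $d\ge1$ and $\Lambda>1$. An \emph{ergodic modulation} is a random field
\[
	\omega(x)=\operatorname{diag}\big(\omega_1(x),\ldots,\omega_d(x)\big),\quad\rho(x),\qquad x\in\ZZ^d,
\]
which is stationary and ergodic under translations and satisfies $\Lambda^{-1}\le\omega_i,\rho\le\Lambda$. With $\nabla_iu(x)=u(x+e_i)-u(x)$ we set
\[
	L_\kappa=\nabla^*(1+|x|)^\kappa\omega\nabla,\qquad H_\kappa=\rho^{-1}L_\kappa .
\]
We regard $H_\kappa$ as a self-adjoint operator in $\ell^2(\ZZ^d,\rho)$, the Friedrichs extension from finitely supported functions. For $\kappa\le2$ it is the only self-adjoint extension. The \emph{homogenized coefficients} are $\bar\rho=\EE\rho(0)$ and the symmetric matrix $\bar A$ given by
\begin{equation}\label{eq:hom}
	p\cdot\bar Ap=\lim_{N\to\infty}N^{-d}\min_{\vphi}\sum_{x\in[0,N)^d}(p+\nabla\vphi)\cdot\omega(p+\nabla\vphi),
\end{equation}
where $\vphi$ vanishes outside $(0,N)^d$. By the subadditive ergodic theorem \cite{AK} the limit exists almost surely and is not random, cf.\ \cite{DM}. Writing $\partial v$ for the gradient in $\RR^d$, we put
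\[
	\lambda_0=\inf\bigg\{\int|X|^2\,\partial v\cdot\bar A\partial v\ud X:\ v\in C_c^\infty(\RR^d\setminus\{0\}),\ \bar\rho\int v^2\ud X=1\bigg\}.
\]
If $\bar A=\bar a\Id$, then $\lambda_0=d^2\bar a/(4\bar\rho)$. Our main result is the following.

\begin{maintheorem}\label{thm:A}
Let $(\omega,\rho)$ be an ergodic modulation on $\ZZ^d$, $d\ge1$. Then almost surely
\[
	\sSC(H_2)=\emptyset\qquad\text{and}\qquad\sAC(H_2)=\sEss(H_2)=[\lambda_0,\infty).
\]
Moreover, there is a locally finite set $\calT\subset\RR$, depending only on $\bar A$ and $\bar\rho$, such that almost surely the eigenvalues of $H_2$ have no accumulation point in $\RR\setminus\calT$.
\end{maintheorem}

The modulation does not decay and its contrast $\Lambda$ is arbitrary. It may be independent from site to site, quasi-periodic with Liouville frequencies, or have correlations decaying as slowly as one likes. For Jacobi matrices there are no embedded eigenvalues either.

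\begin{maintheorem}\label{thm:B}
Let $(\omega,\rho)$ be an ergodic modulation on $\ZZ$, and let $J$ be given by \eqref{eq:jac} with $\kappa=2$. Then
\[
	\lambda_0=\frac{1}{4\,\EE\rho(0)\,\EE[\omega(0)^{-1}]}.
\]
Almost surely $J$ is self-adjoint, $\sAC(J)=\sEss(J)=(-\infty,-\lambda_0]$, the spectral measure is purely absolutely continuous on $(-\infty,-\lambda_0)$, and for Lebesgue almost every $x<-\lambda_0$ the limit
\[
	\lim_{n\to\infty}\frac1{\log n}\sum_{k=0}^np_k(x)^2
\]
exists in $(0,\infty)$.
\end{maintheorem}

The last assertion describes the Christoffel--Darboux kernel on the diagonal. It has a counterpart for generalized eigenvectors in any dimension.

\begin{maintheorem}\label{thm:C}
Let $(\omega,\rho)$ be an ergodic modulation on $\ZZ^d$ and let $\lambda\in(\lambda_0,\infty)\setminus\calT$. Almost surely the following holds. If $L_2u=\lambda\rho u$ and $\sum_{|x|\le r}|u(x)|^2=O(r^\theta)$ for every $\theta>0$, then either $u\in\ell^2(\ZZ^d)$, or the limit
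\[
	\lim_{r\to\infty}\frac1{\log r}\sum_{|x|\le r}\rho(x)|u(x)|^2
\]
exists in $(0,\infty)$.
\end{maintheorem}

The next theorem shows that no other exponent can replace $\kappa=2$. A function on $\ZZ^d$ is \emph{limit-periodic} if it is a uniform limit of periodic ones. Its \emph{hull}, the uniform closure of its translates, is ergodic with respect to the Haar measure.

\begin{maintheorem}\label{thm:D}
Let $d\ge1$ and $\Lambda>1$. If $\kappa>2$, then $\sEss(H_\kappa)=\emptyset$ for every modulation. Furthermore, there is a limit-periodic function $\ZZ^d\to[\Lambda^{-1},\Lambda]$ such that for $\omega\equiv\Id$, every $\rho$ in its hull and every $\kappa\in(0,2)$, all spectral measures of $H_\kappa$ are carried by a set of Hausdorff dimension zero.
\end{maintheorem}

For this modulation, therefore, almost surely $\sAC(H_\kappa)\ne\emptyset$ if and only if $\kappa=2$. We do not characterize the modulations which keep absolutely continuous spectrum for a given $\kappa<2$, and for $d\ge2$ we do not rule out embedded eigenvalues.

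Let us compare Theorem~\ref{thm:A} with earlier results on absolute continuity in the presence of disorder. Decaying independent perturbations were treated by Kiselev, Last and Simon \cite{KLS} and by Breuer and Last \cite{BL} on the half-line, by Froese, Hasler and Spitzer \cite{FHS} on strips, and by Bourgain \cite{Bou} on $\ZZ^2$. The recent preprint \cite{OAI} concerns weak independent disorder in dimensions $d\ge3$. Independence is a hypothesis in all of these theorems. On the deterministic side, square summability of a one-dimensional perturbation, or of its local oscillations, preserves the absolutely continuous spectrum \cite{DK,BD}, but it allows dense embedded eigenvalues \cite{Nab}. As far as we know, Theorem~\ref{thm:A} is new already for $d=1$.

We now describe the proof. A solution of $L_2u=\lambda\rho u$ varies on the scale $|x|$, so in the shell $|x|\asymp2^j$ it sees the modulation through coarse-grained coefficients $\fa_j$. Without mixing, $\fa_j$ may converge arbitrarily slowly, and $H_2$ cannot be treated as a summable or square summable perturbation of its homogenized limit. We use two facts which need stationarity only. First, the homogenization errors relative to $\fa_j$ are square summable in $j$. Second, up to a summable remainder, each error is an exponentially localized sum of martingale differences. The martingale runs from large scales to small ones, and its randomness is the position of the origin in the medium. This takes the place of independence. The eigenvalue equation then reduces to a finite-dimensional recurrence in $j$, for which we prove a theorem of Levinson type.

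Several ingredients are borrowed. The control of correctors by subadditivity defects and the multiscale Poincar\'e inequality come from Armstrong and Smart \cite{AS} and from \cite{AKM}. The leading part of the error is a version of the homogenization commutator of Duerinckx, Gloria and Otto \cite{DGO}. The comparison of ergodic averages with dyadic martingales is due to Jones, Kaufman, Rosenblatt and Wierdl \cite{JKRW}. Our change of variables combines Gordin's martingale approximation \cite{Gor} with the Harris--Lutz transformation \cite{HL}, and the use of fourth moments follows \cite{KLS}. The barriers in Theorem~\ref{thm:D} are in the spirit of Simon and Spencer \cite{SS} and are built from the examples of \cite{DFG}.

Section~\ref{sec:2} collects preliminary facts. The two probabilistic estimates are proved in Section~\ref{sec:3} and turned into a two-scale expansion in Section~\ref{sec:4}. Section~\ref{sec:5} deals with operators with frozen coefficients. The recurrence is derived in Section~\ref{sec:6} and analyzed in Section~\ref{sec:7}. We prove Theorem~\ref{thm:A} in Section~\ref{sec:8}, Theorems~\ref{thm:B} and~\ref{thm:C} in Section~\ref{sec:9}, and Theorem~\ref{thm:D} in Section~\ref{sec:10}. Examples are given in Section~\ref{sec:11}.

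\subsection*{Notation}
The symbols $f\lesssim g$ and $f=O(g)$ mean $|f|\le Cg$. The constant may depend on $d$, $\Lambda$ and a compact range of the spectral parameter, and from Section~\ref{sec:6} on also on the realization. It never depends on the scale. Unmarked norms and scalar products of functions are those of unweighted $\ell^2$ or $L^2$. For matrices, $|\cdot|$ is the Hilbert--Schmidt norm and $\|\cdot\|$ the operator norm.

\section{Preliminaries}\label{sec:2}
This section introduces the norms and the model operators. Up to the end of Section~\ref{sec:9} we write $L=L_2$ and $H=H_2$.

For $d=1$ we also allow the edge $\{-1,0\}$ to be deleted, that is, $\omega(-1)$ may be replaced by $0$ in the definition of $L$ and nowhere else. This affects finitely many of the shells defined below, where all our estimates hold for reasons of finite dimension. After the deletion, the part of $H$ acting on $\NN_0$ is $-\rho^{-1/2}J\rho^{1/2}$.

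\subsection{Self-adjointness}
For real, finitely supported $\chi$ one has
\begin{equation}\label{eq:ims}
	\sprod{L_\kappa(\chi u)}{\chi u}=\Re\sprod{L_\kappa u}{\chi^2u}
	+\sum_{x,i}(1+|x|)^\kappa\omega_i(x)\big(\nabla_i\chi(x)\big)^2\,\Re\big(u(x)\overline{u(x+e_i)}\big).
\end{equation}
Let $\kappa\le2$, $u\in\ell^2$ and $(L_\kappa+\rho)u=0$. For standard cutoffs $\chi$ at radius $R\to\infty$ the last sum tends to zero, so $u=0$. Hence $H_\kappa$ is essentially self-adjoint on finitely supported functions, and $J$ is self-adjoint.

\subsection{Shells}
For $k\in\NN_0$ let $\Omega_k=\{x\in\ZZ^d:2^{k-2}\le1+|x|\le2^{k+2}\}$, and
\begin{align*}
	\|u\|_k^2&=\sum_{x\in\Omega_k}\big(|u(x)|^2+4^k|\nabla u(x)|^2\big),\\
	\|f\|_k^*&=\sup\big\{|\sprod f\psi|:\operatorname{supp}\psi\subset\Omega_k,\ \|\psi\|^2+4^k\|\nabla\psi\|^2\le1\big\}.
\end{align*}
From \eqref{eq:ims} and a partition of unity we get the Caccioppoli inequality
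\begin{equation}\label{eq:cacc}
	\|u\|_k\lesssim\sum_{|l-k|\le3}\big(\|u\|_{\ell^2(\Omega_l)}+\|(L-z\rho)u\|_l^*\big).
\end{equation}
Let $\calO=\{X\in\RR^d:\frac12\le|X|\le2\}$, and define
\[
	(Sv)(X)=2^{d/2}v(2X),\qquad u^{(k)}(X)=2^{kd/2}u(\lfloor2^kX\rfloor).
\]
Thus $S$ is unitary on $L^2(\RR^d)$ and $u^{(k+1)}=Su^{(k)}$. If $k_n\to\infty$ and $\|u_n\|_{k_n+l}$ is bounded for each $l\in\ZZ$, then by the Kolmogorov--Riesz theorem $(u_n^{(k_n)})$ is precompact in $L^2_{\mathrm{loc}}(\RR^d\setminus\{0\})$.

\subsection{Frozen operators and thresholds}
For a pair $\fa=(A,\varrho)$ consisting of a real positive definite matrix and a positive number, let
\[
	P_{\fa,\lambda}v=-\Div(|X|^2A\,\partial v)-\lambda\varrho v,\qquad X\in\RR^d\setminus\{0\}.
\]
This operator commutes with dilations. With $\sigma=X/|X|$,
\[
	P_{\fa,\lambda}\big(|X|^{-d/2+i\xi}h(\sigma)\big)=|X|^{-d/2+i\xi}\,\hat P_{\fa,\lambda}(\xi)h(\sigma),
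\]
where $\hat P_{\fa,\lambda}(\xi)=\hat P_0+\xi\hat P_1+\xi^2\hat P_2$. For real $\xi$ this is the self-adjoint elliptic operator on the unit sphere with the form
\begin{equation}\label{eq:fiber}
	\int\big(Ag\cdot\bar g-\lambda\varrho|h|^2\big)\ud\sigma,\qquad g=(i\xi-d/2)h\sigma+\partial_\sigma h.
\end{equation}
Here $\partial_\sigma$ is the tangential gradient, which is zero for $d=1$. Note that $|g|^2=(\xi^2+d^2/4)|h|^2+|\partial_\sigma h|^2$.

Put $\bar\fa=(\bar A,\bar\rho)$. By Rellich's theorem \cite[Chapter VII]{Kato}, the eigenvalues of $\hat P_{\bar\fa,0}(\xi)/\bar\rho$ form real-analytic branches $\beta(\xi)$, $\xi\in\RR$. By \eqref{eq:fiber} they satisfy $\beta\gtrsim1+\xi^2$ and $|\beta'|\lesssim\beta$. So only finitely many branches take values in a given bounded set, and the union of all ranges is $[\lambda_0,\infty)$. We define $\calT$ as the set of values $\beta(\xi)$ at the points where $\beta'(\xi)=0$ or where $\beta$ meets a branch not identical to it. By analyticity $\calT$ is locally finite. It contains $\lambda_0$.

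\section{Coarse-graining along a random dyadic grid}\label{sec:3}
In this section we prove the two estimates which replace mixing.

Let $s$ be a Haar distributed $d$-tuple of $2$-adic integers, independent of $(\omega,\rho)$. An \emph{$m$-cube} is a set $y+\{0,\ldots,2^m-1\}^d$ with $y\equiv s\bmod2^m$. Its \emph{interior} is $y+\{1,\ldots,2^m-1\}^d$, and likewise for cubes of other sizes. The gradient of a function supported in the interior of a cube is supported in that cube. Let $\square_m$ be the $m$-cube containing $0$. We work on the enlarged probability space. By Fubini's theorem, almost sure statements about $H$ descend to the original one.

The translations $\tau_x(\omega,\rho,s)=(\omega(\cdot+x),\rho(\cdot+x),s-x)$ preserve the measure. We identify a random variable $f$ with the field $f(x)=f\circ\tau_x$, and we let $E_m$ be the averaging of a field over $m$-cubes. By stationarity $E_m$ is symmetric in $L^2(\PP)$. Hence it is the conditional expectation onto the $\sigma$-field $\calF_m$ generated by the fields constant on $m$-cubes. We have $E_0=\Id$, $\calF_{m+1}\subset\calF_m$, and
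\begin{equation}\label{eq:reg}
	f\le2^dE_{m+1}f\qquad\text{for $\calF_m$-measurable }f\ge0.
\end{equation}
We write $D_m=E_m-E_{m+1}$.

\subsection{The square function}
Let $\vphi_m^l$ be the function which vanishes outside the interiors of $m$-cubes and solves $\nabla^*\omega(e_l+\nabla\vphi_m^l)=0$ in these interiors. Put $\vphi_m=(\vphi_m^1,\ldots,\vphi_m^d)$, and let $\nabla\vphi_m$ be the matrix with columns $\nabla\vphi_m^l$. In particular $\vphi_0=0$. Define
\[
	q_m=\omega(\Id+\nabla\vphi_m),\qquad A_m=E_mq_m,\qquad\rho_m=E_m\rho,\qquad\fa_m=(A_m,\rho_m).
\]
Summation by parts gives $E_m\nabla\vphi_m=0$ and $A_m=E_m(\Id+\nabla\vphi_m)^t\omega(\Id+\nabla\vphi_m)$. So $p\cdot A_mp$ is the normalized minimum from \eqref{eq:hom} for an $m$-cube. It follows that $\Lambda^{-1}\le A_m\le\Lambda$ and $E_m|\nabla\vphi_m|^2\lesssim1$. For $m\ge1$ set
\[
	\dot\vphi_m=\vphi_m-\vphi_{m-1},\qquad\delta_m^2=E_m\big(|\nabla\dot\vphi_m|^2+|\fa_{m-1}-\fa_m|^2\big).
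\]

\begin{lemma}\label{lem:sq}
We have $\sum_m\EE\delta_m^2\lesssim1$, and $\fa_m\to\bar\fa$ almost surely. Moreover,
\begin{equation}\label{eq:incr}
	|\fa_{m+1}-\fa_m|\lesssim\delta_{m+1},\qquad\fa_{m+1}-\fa_m=-D_m\fa_m+O(\delta_{m+1}^2).
\end{equation}
\end{lemma}
\begin{proof}
The function $\dot\vphi_m$ vanishes outside the interiors of $m$-cubes, so $E_m(\nabla\dot\vphi_m)^tq_m=0$. Therefore
\begin{equation}\label{eq:sub}
	E_mA_{m-1}-A_m=E_m(\nabla\dot\vphi_m)^t\omega\nabla\dot\vphi_m\ge0.
\end{equation}
The product of two non-negative matrices has non-negative trace, hence
\[
	E_m|A_{m-1}-A_m|^2=E_m|A_{m-1}|^2-|A_m|^2-2\tr\big((E_mA_{m-1}-A_m)A_m\big)\le E_m|A_{m-1}|^2-|A_m|^2.
\]
For $\rho_m$ the same holds with equality. Thus
\[
	\EE\delta_m^2\le\Lambda\,\EE(\tr A_{m-1}-\tr A_m)+\EE|\fa_{m-1}|^2-\EE|\fa_m|^2,
\]
and the sum telescopes. Formulas \eqref{eq:incr} follow from \eqref{eq:reg} and \eqref{eq:sub}. Finally, $p\cdot A_mp$ and $\rho_m$ are bounded reversed submartingales, so they converge almost surely. Since $\fa_m$ has the law of the corresponding quantity for the cube $[0,2^m)^d$, the limit is $\bar\fa$.
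\end{proof}

Let $Q_j$ be the union of the cubes $\square_j+2^jy$, $y\in\{-9,\ldots,9\}^d$. Its interior contains the ball $|x|\le2^{j+3}$. We write $\avg$ for the average over $Q_j$, and $\|\psi\|_{Q_j}^2=\avg|\psi|^2$. The coefficient $\fa_j$ and the flux $q_j$ jump across the faces of $j$-cubes. We measure this by
\begin{equation}\label{eq:o}
	o_j=\max_{x\in Q_j}|\fa_j(x)-\fa_j(0)|+\sup_\psi|\avg q_j^t\nabla\psi|,
\end{equation}
where $\psi$ is supported in the interior of $Q_j$ and $\|\nabla\psi\|_{Q_j}\le1$. The \emph{homogenization error} at scale $j$ is
\[
	\eps_j=2^{-j/2}+o_j+\sum_{m=1}^j2^{(m-j)/2}\|\delta_m\|_{Q_j}.
\]
Observe that $\delta_j(0)\lesssim\eps_j\lesssim1$.

\begin{proposition}\label{prop:eps}
We have $\sum_j\EE\eps_j^2<\infty$ and $\|\vphi_j\|_{Q_j}\lesssim2^j\eps_j$. Let $F$ be either $\rho-\rho_j(0)$ or an entry of $q_j-A_j(0)$. Then for all $\psi$,
\begin{equation}\label{eq:weak}
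	|\avg F\psi|\lesssim\eps_j\|\psi\|_{Q_j}^{1/2}\big(\|\psi\|_{Q_j}+2^j\|\nabla\psi\|_{Q_j}\big)^{1/2}.
\end{equation}
If $\psi$ is supported in $|x|\le2^{j+2}$, $|\psi|+2^j|\nabla\psi|\le1$, and $e\in\{0,e_1,\ldots,e_d\}$, then
\begin{equation}\label{eq:prod}
	|\avg F\psi\,\vphi_j(\cdot+e)|\lesssim2^j\eps_j^2.
\end{equation}
\end{proposition}
\begin{proof}
By stationarity $\EE\|\delta_m\|_{Q_j}^2=\EE\delta_m^2$. The variable $o_j$ depends only on $\omega$, $\rho$ and $s\bmod2^j$. The event $Q_j\subset\square_{j+5}$ is independent of these and has probability $(14/32)^d$. On this event $\fa_{j+5}$ is constant on $Q_j$ and $\nabla^*q_{j+5}=0$ in the interior of $Q_j$, so
\[
	o_j^2\lesssim\sum_{m=j+1}^{j+5}E_{j+5}\delta_m^2 .
\]
Hence $\EE o_j^2\lesssim\sum_{m=j+1}^{j+5}\EE\delta_m^2$, and the first assertion follows from Lemma~\ref{lem:sq} and Young's inequality. The Poincar\'e inequality in $m$-cubes gives
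\begin{equation}\label{eq:dotphi}
	2^{-m}\|\dot\vphi_m\|_{Q_j}+\|\nabla\dot\vphi_m\|_{Q_j}\lesssim\|\delta_m\|_{Q_j},\qquad m\le j,
\end{equation}
and summing over $m$ we obtain the bound on $\vphi_j$.

For $m\le j$ we have $E_mq_j=A_m+E_m\omega\nabla(\vphi_j-\vphi_m)$. Thus $\|E_mF\|_{Q_j}\lesssim o_j+\sum_{m<l\le j}\|\delta_l\|_{Q_j}$, and consequently
\[
	\sum_{m=0}^j2^{(m-j)/2}\|E_mF\|_{Q_j}\lesssim\eps_j .
\]
Now write $\avg F\psi=\avg(E_jF)(E_j\psi)+\sum_{m<j}\avg(E_mF)(D_m\psi)$. The norm $\|D_m\psi\|_{Q_j}$ is at most a constant times each of $\|\psi\|_{Q_j}$ and $2^m\|\nabla\psi\|_{Q_j}$, hence also their geometric mean. This proves \eqref{eq:weak}.

By \eqref{eq:dotphi}, the estimate \eqref{eq:weak} applied to $\psi\dot\vphi_m(\cdot+e)$ yields the bound $2^j\eps_j2^{(m-j)/2}\|\delta_m\|_{Q_j}$. Summing over $m\le j$ gives \eqref{eq:prod}.
\end{proof}

\subsection{The martingale structure}
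Consider the field
\[
	\Theta_j=(q_j-A_j\nabla\vphi_j,\ \rho),\qquad E_j\Theta_j=\fa_j .
\]
For a function $\psi$ on the ball $|X|<4$ with values in $\CC^{d\times d}\times\CC$, put
\[
	Y_j(\psi)=2^{-jd}\sum_x\psi(2^{-j}x)\cdot\big(\Theta_j(x)-\fa_j(0)\big).
\]
We regard $Y_j$ as a random element of the dual of the Sobolev space $H_0^{d+3}$ on that ball. Then $\hat Y_j=(Y_j,D_j\fa_j)$ takes values in a fixed Hilbert space.

\begin{proposition}\label{prop:mart}
There are $\calF_l$-measurable variables $\Gamma_l$ with $\sum_l\EE\Gamma_l^2<\infty$ such that almost surely
\[
	\hat Y_j=\sum_{l\ge0}D_l\hat Y_j,\qquad\|D_l\hat Y_j\|\le2^{-|j-l|/8}\,\Gamma_l .
\]
\end{proposition}
\begin{proof}
Let $\psi$ be scalar with $\|\psi\|_{C^1}\le1$, and let $T$ be the operator on $L^2(\PP)$ given by
\[
	Tf=2^{-jd}\sum_x\psi(2^{-j}x)\big(f\circ\tau_x-E_jf\big).
\]
Then $Y_j$ is obtained by applying such operators to the entries of $\Theta_j$. We claim that
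\begin{equation}\label{eq:T}
	\|T(\Id-E_m)\|\lesssim2^{m-j}\quad(m\le j),\qquad\|TE_m\|\lesssim2^{(j-m)/2}\quad(m\ge j).
\end{equation}
If $m\le j$ and $E_mf=0$, then $E_jf=0$ and we may subtract a constant from $\psi(2^{-j}\cdot)$ on each $m$-cube. This gives the first bound. If $m\ge j$ and $f=E_mf$, then $E_jf=f$, and $f(x)=f(0)$ unless $x\notin\square_m$. The conditional probability of the last event given $\calF_m$ is $O(2^{-m}|x|)$. Using this for $x$ and for $-x$, we get by stationarity $\EE|f(x)-f(0)|^2\lesssim2^{-m}|x|\,\EE|f|^2$. This gives the second bound.

The adjoint $T^*$ has the same form as $T$, so it also satisfies \eqref{eq:T}. It follows that $Tf=\sum_{l,m}D_lTD_mf$ and
\[
	\|D_lTD_m\|\le\min\{\|D_lT\|,\|TD_m\|\}\lesssim2^{-(|j-l|+|j-m|)/4}.
\]
For $m\le j$ we have $E_m\Theta_j=\fa_m+\big(E_m(\omega-A_j)\nabla(\vphi_j-\vphi_m),0\big)$. For $m\ge j$ we have $E_m\Theta_j=\fa_m+E_m(\fa_j-\fa_m)$. In both cases
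\[
	\|D_m\Theta_j\|_{L^2(\PP)}\lesssim\sum_{|i-j|\le|m-j|+1}\|\delta_i\|_{L^2(\PP)} .
\]
Therefore $\|D_lY_j(\psi)\|_{L^2(\PP)}\lesssim2^{-|j-l|/4}t_j\|\psi\|_{C^1}$, where $t_j=\sum_i2^{-|i-j|/4}\|\delta_i\|_{L^2(\PP)}$ is square summable.

The embedding of $H_0^{d+3}$ into $H_0^{\lfloor d/2\rfloor+2}\subset C^1$ is Hilbert--Schmidt. Summing over an orthonormal basis we obtain $\EE\|D_lY_j\|^2\lesssim2^{-|j-l|/2}t_j^2$. The same bound is clear for $D_lD_j\fa_j$, which vanishes unless $l=j$. It remains to set $\Gamma_l=\sum_j2^{|j-l|/8}\|D_l\hat Y_j\|$.
\end{proof}

From now on $\fa_j$ and $\delta_j$ without an argument denote the values at the origin, and $P_j=P_{\fa_j,\lambda}$.

\section{The two-scale expansion}\label{sec:4}
In this section we compare $L-\lambda\rho$ on the $j$th shell with $P_j$, up to an error which is quadratic in $\eps_j$. Let $k_0$ be a large constant depending on $d$. For $v\in C^\infty(\RR^d\setminus\{0\})$ let $\|v\|_{C^3}$ denote the norm on $\{\frac18\le|X|\le8\}$, and define
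\[
	I_jv(x)=(S^{-j}v)(x)+\vphi_j(x)\cdot\partial(S^{-j}v)(x),\qquad x\in\ZZ^d\setminus\{0\},
\]
with $I_jv(0)=0$. If $v$ is supported in $\calO$, we put
\[
	R_j(v,u)=\sprod{u}{(L-\lambda\rho)I_jv}-\sprod{u^{(j)}}{P_jv},\qquad
	v\otimes w=\big(|X|^2\,\partial w\,(\partial\bar v)^t,\ -\lambda w\bar v\big).
\]

\begin{theorem}\label{thm:two}
Let $j\ge k_0$ and $\lambda\in\RR$. Let $v,w$ be smooth with $\|v\|_{C^3},\|w\|_{C^3}\le1$ and $\operatorname{supp}v\subset\calO$. Then
\begin{gather}
	\label{eq:zero}
	\|I_jw\|_j\lesssim1,\qquad\|(I_jw)^{(j)}-w\|_{L^2(1/4\le|X|\le4)}\lesssim\eps_j,\\
	\label{eq:first}
	|R_j(v,u)|\lesssim\eps_j\|u\|_j\qquad\text{for all }u.
\end{gather}
If in addition $P_jw=0$, then
\begin{equation}\label{eq:second}
	R_j(v,I_jw)=Y_j(v\otimes w)+O(\eps_j^2).
\end{equation}
\end{theorem}
\begin{proof}
We may assume that all functions are real. Let $h=2^{-j}$ and $\eps=\eps_j$, so that $h\le\eps^2$. We transfer everything to $h\ZZ^d$. In this proof $\nabla$ is the difference quotient with step $h$, and $\int$ is the sum with weight $h^d$. Put $U=h^{-d/2}u(\cdot/h)$ and $\Phi=h\vphi_j(\cdot/h)$. Then $I_jv$ becomes $\tilde v=v+\Phi\cdot\partial v$, and similarly $I_jw$ becomes $\tilde w$. Write
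\[
	A=A_j(0),\qquad\varrho=\rho_j(0),\qquad F=q_j-A,\qquad f=\rho-\varrho .
\]
On $|X|\le8$ we have $\|\Phi\|\lesssim\eps$ and $\|\nabla\Phi\|\lesssim1$. By the Leibniz rule,
\begin{equation}\label{eq:leib}
	\nabla\tilde v=\nabla v+(\nabla\Phi)\partial v+r,\qquad r_i=\Phi(\cdot+he_i)\cdot\nabla_i\partial v,\qquad\|r\|\lesssim\eps .
\end{equation}
The same holds locally for $w$, which proves \eqref{eq:zero}.

Let $g=|X|^2\partial v$. By \eqref{eq:leib}, the flux $(h+|X|)^2\omega\nabla\tilde v$ equals $(A+F)g+|X|^2\omega r$ up to $O(h)$ in $L^2$. After summation by parts, the term $Ag$ cancels the differential part of $P_jv$ up to $O(h)$. Hence
\begin{equation}\label{eq:R}
	R_j(v,u)=\int Fg\cdot\nabla U+\int|X|^2\omega r\cdot\nabla U-\lambda\int\big(fv+\rho(\tilde v-v)\big)U+O(h\|u\|_j).
\end{equation}
Moreover,
\begin{equation}\label{eq:divcurl}
	\int Fg\cdot\nabla U=\sum_l\int q_je_l\cdot\nabla(g_lU)-\sum_{i,l}\int F_{il}\,U(\cdot+he_i)\nabla_ig_l .
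\end{equation}
The first sum is $O(\eps\|u\|_j)$ by \eqref{eq:o}. The second sum and $\int fvU$ satisfy the same bound by \eqref{eq:weak}. The remaining terms of \eqref{eq:R} contain a factor $r$ or $\tilde v-v$. This proves \eqref{eq:first}.

To prove \eqref{eq:second} we take $U=\tilde w$ in \eqref{eq:R} and compute the three integrals modulo $O(\eps^2)$, which we indicate by $\equiv$. By \eqref{eq:prod}, the integral of a product of $F$ or $f$, a shift of $\Phi$, and a Lipschitz function supported near $\calO$ is $\equiv0$.

For the first integral, apply \eqref{eq:divcurl} to $U=\Phi\cdot\partial w$. This function vanishes outside the interiors of $j$-cubes, and $\nabla^*q_j=0$ in those interiors, so the first sum is zero. The second sum is $\equiv0$. Thus
\[
	\int Fg\cdot\nabla\tilde w\equiv\int|X|^2F\partial v\cdot\partial w .
\]
For the second integral, let $g'=|X|^2\partial w$. Then $|X|^2\omega\nabla\tilde w=(A+F)g'+O(\eps)$ in $L^2$, and $\int r\cdot Fg'\equiv0$. Since $r=\nabla(\tilde v-v)-(\nabla\Phi)\partial v$,
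\[
	\int|X|^2\omega r\cdot\nabla\tilde w\equiv\int r\cdot Ag'\equiv-\int(\tilde v-v)\Div(Ag')-\int|X|^2A(\nabla\Phi)\partial v\cdot\partial w .
\]
For the third integral,
\[
	\int\big(fv+\rho(\tilde v-v)\big)\tilde w\equiv\int fvw+\varrho\int(\tilde v-v)w .
\]
The terms containing $\tilde v-v$ add up to $\int(\tilde v-v)P_jw=0$. We are left with
\[
	R_j(v,I_jw)\equiv\int|X|^2(q_j-A\nabla\Phi-A)\partial v\cdot\partial w-\lambda\int fvw .
\]
Finally we replace $A\nabla\Phi$ by $A_j(\cdot)\nabla\Phi$. Summing by parts in each $j$-cube, where $A_j$ is constant, we see that the error is $O(o_j\|\Phi\|)=O(\eps^2)$. The resulting expression is $Y_j(v\otimes w)$.
\end{proof}

\section{Diagonalization of the frozen operators}\label{sec:5}
In this section we parametrize the oscillating solutions of $P_{\fa,\lambda}v=0$ so that the dilation acts unitarily.

\begin{proposition}\label{prop:frame}
Let $\lambda_1\in\RR\setminus\calT$. There are $\nu\in\NN_0$, $\alpha>0$, a compact interval $K$ with $\lambda_1$ in its interior, and a closed ball $\fB$ centered at $\bar\fa$, with the following property. For $(\fa,\lambda)\in\fB\times K$ there are a unitary $\nu\times\nu$ matrix $Z$ and linear maps
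\[
	\Psi,V:\CC^\nu\to C^\infty(\RR^d\setminus\{0\}),\qquad\calC:L^2(\tfrac12\le|X|\le1)\to\CC^\nu,
\]
depending smoothly on $(\fa,\lambda)$, such that $Vb$ is supported in $\calO$ and, with $P=P_{\fa,\lambda}$,
\begin{enumerate}[(i)]
\item $P\Psi=0$, $S\Psi=\Psi Z$ and $\calC\Psi=\Id$;
\item $\sprod{(Z^{-1}\calC S-\calC)U}{b}=\sprod{U}{PVb}$ for all $U\in L^2(\calO)$ and $b\in\CC^\nu$;
\item if $\fa=\bar\fa$, $PU=0$ on $\RR^d\setminus\{0\}$, and $\|S^kU\|_{L^2(\calO)}\lesssim2^{\alpha|k|}$ for $k\in\ZZ$, then $U$ is in the range of $\Psi$.
\end{enumerate}
One has $\nu=0$ exactly when $\lambda_1<\lambda_0$. If $d=1$ and $\lambda_1>\lambda_0$, then (iii) holds for every $\alpha>0$.
\end{proposition}
\begin{proof}
Start at $(\bar\fa,\lambda_1)$. Let $\xi_1,\ldots,\xi_p$ be the real points at which $\hat P(\xi)$ has a non-trivial kernel. Let $W_s:\CC^{\nu_s}\to\ker\hat P(\xi_s)$ be unitary, and put $\nu=\sum_s\nu_s$. Since $\lambda_1\notin\calT$, all branches through $(\xi_s,\lambda_1)$ coincide with one function $\beta_s$, and $\beta_s'(\xi_s)\ne0$. By first order perturbation theory,
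\begin{equation}\label{eq:vel}
	W_s^*\hat P'(\xi_s)W_s=\bar\rho\beta_s'(\xi_s)\Id .
\end{equation}
For $(\fa,\lambda)$ nearby consider the equation
\[
	\hat P_0W+\hat P_1W\Xi+\hat P_2W\Xi^2=0,\qquad W_s^*W=\Id,
\]
for a map $W$ from $\CC^{\nu_s}$ to $H^2$ of the sphere and a $\nu_s\times\nu_s$ matrix $\Xi$. Its linearization at $(W_s,\xi_s\Id)$ is
\[
	(W',\Xi')\mapsto\hat P(\xi_s)W'+\hat P'(\xi_s)W_s\Xi',\qquad W_s^*W'=0,
\]
which is invertible by \eqref{eq:vel}. The implicit function theorem and elliptic regularity give a smooth family of smooth solutions $(W,\Xi_s)$. The functions $\Psi_sb=|X|^{-d/2}W(\sigma)|X|^{i\Xi_s}b$ are annihilated by $P$, and the unitary dilation by $e^t$ acts on them as $b\mapsto e^{it\Xi_s}b$.

Let $\chi$ be smooth and radial, with $\chi=0$ for $|X|\le\frac12$ and $\chi=1$ for $|X|\ge1$. On solutions of $Pv=0$ define the flux
\[
	[v,w]=\sprod{v}{iP(\chi w)}=\sprod{v}{i(P\chi-\chi P)w}.
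\]
This form is Hermitian. It does not change if a compactly supported function is added to $\chi$, hence it is invariant under dilations. At the base point, integration in $\log|X|$ gives $[\Psi_sc,\Psi_sb]=\sprod{W_sc}{\hat P'(\xi_s)W_sb}$. By \eqref{eq:vel} this is a definite form, and it stays definite nearby. After a smooth change of basis in $\CC^{\nu_s}$ we may assume that it equals $\pm\sprod cb$. Then dilation invariance makes $\Xi_s$ Hermitian. It also shows that different $s$ are orthogonal for the flux, because the spectra of the matrices $\Xi_s$ are disjoint.

Put $\Psi=\bigoplus\Psi_s$, $Z=\bigoplus2^{i\Xi_s}$, and let $\Sigma=\bigoplus\pm\Id$ be the matrix of the flux. Define
\[
	\sprod{\calC U}{b}=\sprod{U}{iP(\chi\Psi\Sigma b)},\qquad Vb=i\big(\chi(\cdot/2)-\chi\big)\Psi\Sigma b .
\]
Then (i) is clear. Since $Z$ is unitary and commutes with $\Sigma$,
\[
	\sprod{Z^{-1}\calC SU}{b}=\sprod{SU}{iP(\chi S\Psi\Sigma b)}=\sprod{U}{iP(\chi(\cdot/2)\Psi\Sigma b)},
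\]
which gives (ii).

For (iii) we use the classical contour argument of \cite{AN}. Let $\fa=\bar\fa$. In any horizontal strip $\hat P(\xi)$ is uniformly coercive for large $|\Re\xi|$, so its inverse is meromorphic. Near $\xi_s$ the inverse is the sum of a holomorphic function and $\Pi_s(\xi)/(\bar\rho(\beta_s(\xi)-\lambda))$, where $\Pi_s(\xi)$ is the eigenprojection of rank $\nu_s$. If $\alpha$ and then $K$ are small enough, the only poles in $|\Im\xi|\le2\alpha$ are therefore simple real poles $\xi_s(\lambda)$. For $d=1$ and $K\subset(\lambda_0,\infty)$ this is true for every $\alpha$, since $\hat P(\xi)=\bar A(\xi^2+\frac14)-\lambda\bar\rho$.

Let $U$ be as in (iii). The function $P(\chi U)$ is smooth and compactly supported. Let $\hat F$ be the Fourier transform of $|X|^{d/2}P(\chi U)$ in the variable $\log|X|$. The transform of $|X|^{d/2}\chi U$ on $\Im\xi=-2\alpha$ is $\hat P(\xi)^{-1}\hat F(\xi)$, and that of $|X|^{d/2}(1-\chi)U$ on $\Im\xi=2\alpha$ is $-\hat P(\xi)^{-1}\hat F(\xi)$. Adding the two inversion formulas and using the residue theorem, we get
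\begin{equation}\label{eq:bloch}
	U=\sum_s|X|^{-d/2+i\xi_s(\lambda)}h_s(\sigma),\qquad h_s\in\operatorname{ran}\Pi_s(\xi_s(\lambda)).
\end{equation}
These functions form a space of dimension $\nu$. It contains the range of $\Psi$, so it is equal to that range.
\end{proof}

\section{Reduction to transfer matrices}\label{sec:6}
In this section we reduce the eigenvalue equation to a recurrence in $\CC^\nu$. We fix $\lambda_1\notin\calT$ and the objects from Proposition~\ref{prop:frame}. Define a linear map $B=B(\fa,\lambda)$, from the space of values of $\hat Y_j$ to $\nu\times\nu$ matrices, by
\[
	\sprod{B(Y,\fb)c}{b}=-Y(Vb\otimes\Psi c)-\sprod{Z^{-1}(\partial_\fa\calC\cdot\fb)\Psi Zc}{b}.
\]
We extend $Z,\Psi,V,\calC,B$ to all $\fa$ by composing with the nearest point projection onto $\fB$. They are non-random, bounded and Lipschitz. A subscript $j$ means evaluation at $(\fa_j,\lambda)$. The \emph{transfer matrices} are
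\[
	\calX_j(\lambda)=Z_j(\Id+B_j\hat Y_j).
\]
Set $\eta_j=\sum_{k\ge0}2^{-\alpha|k-j|}\eps_k$. Since $\eps_0\ge1$, and by \eqref{eq:incr},
\begin{equation}\label{eq:eta}
	2^{-\alpha j}+\sum_{k\ge0}2^{-\alpha|k-j|}|\fa_k-\fa_j|\lesssim\eta_j .
\end{equation}
By Section~\ref{sec:3}, almost surely $\sum\eta_j^2<\infty$, $\hat Y_j\to0$ and $\fa_j\to\bar\fa$. In the rest of this section we fix such a realization.

We call $\lambda\in K$ \emph{trapped} if $(L-\lambda\rho)u=0$ has a non-zero solution with $\sup_k2^{\alpha k}\|u\|_k<\infty$.

\begin{proposition}\label{prop:apriori}
Only finitely many $\lambda\in K$ are trapped. There are $j_0$, $y_0>0$ and a finite set $\calN\subset\ZZ^d$ such that for $j\ge j_0$, $\lambda\in K$, $0\le y\le y_0$ and $z=\lambda+iy$,
\begin{equation}\label{eq:apriori}
	\sup_k2^{-\alpha|k-j|}\|u\|_k\lesssim\sup_k2^{-\alpha|k-j|}\|(L-z\rho)u\|_k^*+|\calC_ju^{(j)}|+2^{-\alpha j}\|u\|_{\ell^2(\calN)}
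\end{equation}
whenever the left-hand side is finite. If $\lambda$ is restricted to a compact subinterval without trapped points, one can take $\calN=\emptyset$.
\end{proposition}
\begin{proof}
Put $g^j_k=2^{\alpha(j-|k-j|)}$ and $g^\infty_k=2^{\alpha k}$. Everything follows from one compactness statement.

\begin{claim}\label{clm:comp}
Let $\lambda_n\to\lambda$ in $K$, $y_n\to0$, $z_n=\lambda_n+iy_n$, and $j_n\to\infty$, where $j_n=\infty$ is allowed. Suppose that
\[
	\sup_kg_k^{j_n}\|u_n\|_k=1,\qquad\sup_kg_k^{j_n}\|(L-z_n\rho)u_n\|_k^*\to0,
\]
and that $2^{\alpha j_n}\calC_{j_n}u_n^{(j_n)}\to0$ along the finite $j_n$. Then a subsequence of $(u_n)$ has a non-zero pointwise limit, and $\lambda$ is trapped.
\end{claim}

By \eqref{eq:cacc} there are $k_n$ with $g_{k_n}^{j_n}\|u_n\|_{\ell^2(\Omega_{k_n})}\gtrsim1$. If $(k_n)$ has a bounded subsequence, then a further subsequence of $(u_n)$ converges pointwise to a non-zero solution with $\|u\|_k\le2^{-\alpha k}$, as claimed.

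Suppose that $k_n\to\infty$. Along a subsequence, $g_{k_n}^{j_n}u_n^{(k_n)}$ converges in $L^2_{\mathrm{loc}}(\RR^d\setminus\{0\})$ to some $U\ne0$ with $\|S^lU\|_{L^2(\calO)}\lesssim2^{\alpha|l|}$. Applying \eqref{eq:first} at the scales $k_n+l$, we get $P_{\bar\fa,\lambda}U=0$. By Proposition~\ref{prop:frame}, $U=\Psi c$, and $|c|=|\calC S^lU|$ for all $l\in\ZZ$. We may assume that $j_n-k_n$ is constant or tends to $\pm\infty$. If it equals $l$, then $\calC S^lU=0$ by hypothesis. If it tends to $\pm\infty$, then $\|S^lU\|_{L^2(\calO)}\lesssim2^{\mp\alpha l}$ for all $l\in\ZZ$. In each case $c=0$. This contradiction proves the claim.

If \eqref{eq:apriori} failed for every choice of the constants and of $\calN$, we would obtain a sequence as in Claim~\ref{clm:comp} which tends to zero pointwise. If it failed with $\calN=\emptyset$ on a compact subinterval, the claim would give a trapped point there. Finally, suppose that there are infinitely many trapped points. The corresponding solutions, normalized as in the claim with $j_n=\infty$, are bounded and pairwise orthogonal in $\ell^2(\ZZ^d,\rho)$. So they tend to zero pointwise, again contradicting the claim.
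\end{proof}

Next we build approximate solutions. Fix a smooth $\zeta$ supported in $\calO$ with $\sum_{k\in\ZZ}\zeta(2^{-k}X)=1$ for $X\ne0$.

\begin{lemma}\label{lem:quasi}
Let $(\fa,\lambda)\in\fB\times K$ and $v=\Psi(\fa,\lambda)c$. Let $|\theta_k|\le1$, with $\theta_k=0$ for $k<k_0$. Then $\tilde u=\sum_k\theta_kI_k(\zeta S^kv)$ satisfies $\|\tilde u\|_l\lesssim|c|$ and
\[
	\|(L-\lambda\rho)\tilde u\|_l^*\lesssim|c|\sum_{|k-l|\le4}\big(|\theta_k|(\eps_k+|\fa_k-\fa|)+|\theta_k-\theta_l|\big).
\]
\end{lemma}
\begin{proof}
Since $S^kv=\Psi Z^kc$, we have $\|\zeta S^kv\|_{C^3}\lesssim|c|$, and the first bound follows from \eqref{eq:zero}. Let $\psi$ be as in the definition of $\|\cdot\|_l^*$. Only $|k-l|\le4$ contribute to $\sprod{\psi}{(L-\lambda\rho)\tilde u}$. By \eqref{eq:first} and dilation invariance, the $k$th term equals
\[
	\theta_k\sprod{\psi^{(0)}}{P_{\fa,\lambda}(\zeta(2^{-k}\cdot)v)}+O\big(|\theta_k|(\eps_k+|\fa_k-\fa|)|c|\big).
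\]
These scalar products are $O(|c|)$ and their sum over $k$ is zero, because $P_{\fa,\lambda}v=0$. Hence their coefficients $\theta_k$ may be replaced by $\theta_k-\theta_l$.
\end{proof}

\begin{theorem}\label{thm:red}
After increasing $j_0$ and decreasing $y_0$, the following holds in the setting of Proposition~\ref{prop:apriori}. Let $(L-z\rho)u=f$ with $\sup_k2^{-\alpha k}\|u\|_k<\infty$, let
\[
	M>\|u\|_{\ell^2(\calN)}+\sup_k2^{\alpha k}\|f\|_k^*,
\]
and put $c_j=\calC_ju^{(j)}$. Then for $j\ge j_0$,
\begin{equation}\label{eq:approx}
	\|u-I_j\Psi_jc_j\|_j\lesssim(\eta_j+y)|c_j|+2^{-\alpha j}M .
\end{equation}
If $|c_j|\ge2^{-\alpha j/2}M$ for some $j\ge j_0$, then this inequality persists for all larger $j$, and from that index on
\begin{equation}\label{eq:rec}
	|c_{j+1}-\calX_j(\lambda)c_j|\le\vartheta_j|c_j|,\qquad\vartheta_j=C(\eta_j^2+y+2^{-\alpha j/2})\le\tfrac12 .
\end{equation}
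\end{theorem}
\begin{proof}
Fix $j$. Take $\tilde u$ from Lemma~\ref{lem:quasi} with $\fa=\fa_j$, $v=S^{-j}\Psi_jc_j$, and $\theta_k=1$ for $k\ge k_0$. By \eqref{eq:eta},
\[
	\sup_k2^{-\alpha|k-j|}\|(L-z\rho)\tilde u\|_k^*+2^{-\alpha j}\|\tilde u\|_{\ell^2(\calN)}\lesssim(\eta_j+y)|c_j|.
\]
On $\Omega_j$ and its neighbors,
\[
	\tilde u-I_j\Psi_jc_j=\sum_{|k-j|\le3}(\vphi_k-\vphi_j)\cdot\partial\big(\zeta(2^{-k}\cdot)v\big),
\]
so \eqref{eq:dotphi} gives $\|\tilde u-I_j\Psi_jc_j\|_j\lesssim\eps_{j+3}|c_j|$. Together with \eqref{eq:zero} and $\calC_j\Psi_j=\Id$, this shows that $|\calC_j(u-\tilde u)^{(j)}|\lesssim\eta_j|c_j|$. Now \eqref{eq:apriori} applied to $u-\tilde u$ yields \eqref{eq:approx}.

In the rest of the proof $\equiv$ means equality up to $O\big((\eta_j^2+y)|c_j|+2^{-\alpha j}M\big)$. We write
\[
	Z_j^{-1}c_{j+1}-c_j=(Z_j^{-1}\calC_jS-\calC_j)u^{(j)}+Z_j^{-1}(\calC_{j+1}-\calC_j)Su^{(j)} .
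\]
By Proposition~\ref{prop:frame}(ii), the scalar product of the first term with a unit vector $b$ is
\[
	\sprod{u^{(j)}}{P_jV_jb}=\sprod{f+iy\rho u}{I_jV_jb}-R_j(V_jb,u)
	\equiv-R_j(V_jb,I_j\Psi_jc_j)\equiv-Y_j(V_jb\otimes\Psi_jc_j).
\]
Here we used \eqref{eq:first} and \eqref{eq:approx}, and then \eqref{eq:second}. By \eqref{eq:incr}, \eqref{eq:zero} and \eqref{eq:approx}, the second term is
\[
	\equiv Z_j^{-1}(\calC_{j+1}-\calC_j)\Psi_jZ_jc_j\equiv-Z_j^{-1}\big((\partial_\fa\calC)_j\cdot D_j\fa_j\big)\Psi_jZ_jc_j .
\]
Hence $c_{j+1}\equiv\calX_jc_j$. If $|c_j|\ge2^{-\alpha j/2}M$, this is \eqref{eq:rec}. Since $Z_j$ is unitary and $\hat Y_j\to0$, it also gives $|c_{j+1}|\ge2^{-\alpha/2}|c_j|$, provided that $j_0$ is large and $y_0$ is small. Induction finishes the proof.
\end{proof}

\section{A theorem of Levinson type}\label{sec:7}
In this section we study sequences of non-zero vectors satisfying
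\begin{equation}\label{eq:orbit}
	|c_{j+1}-\calX_j(\lambda)c_j|\le\vartheta_j|c_j|,\qquad0\le\vartheta_j\le\tfrac12 .
\end{equation}
The errors in \eqref{eq:rec} depend on the whole medium, so we must not assume that they are adapted to $(\calF_j)$. Let $U_j=Z_{j-1}\cdots Z_0$.

\begin{theorem}\label{thm:lev}
\leavevmode
\begin{enumerate}[(i)]
\item Almost surely there are $j_1$, $C$ and measurable functions $\calG_n:K\to[1,\infty)$ with
\[
	\liminf_{n\to\infty}\int_K\calG_n(\lambda)^4\ud\lambda<\infty,
\]
such that if $\lambda\in K$, $j_1\le k\le l\le n$, and \eqref{eq:orbit} holds for $k\le j<l$, then
\[
	|c_k|\le C\,\calG_n(\lambda)\exp\Big(C\sum_{k\le j<l}\vartheta_j\Big)|c_l|.
\]
\item For each $\lambda\in K$ the following holds almost surely. If \eqref{eq:orbit} holds for all large $j$ and $\sum\vartheta_j<\infty$, then $U_j^{-1}c_j$ converges to a non-zero vector.
\end{enumerate}
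\end{theorem}
\begin{proof}
We first change variables so that the perturbation becomes a martingale difference. Put
\[
	d_{j,l}=Z_{l+1}^{\,l+1-j}\,(B_{l+1}D_l\hat Y_j)\,Z_{l+1}^{\,j-l-1},\qquad
	\tilde d_{j,l}=U_{l+1}^{-1}d_{j,l}U_{l+1}.
\]
By Proposition~\ref{prop:mart}, $\|d_{j,l}\|\lesssim2^{-|j-l|/8}\Gamma_l$ with a non-random constant. The matrices $Z_j$ are unitary, and $Z$ and $B$ are Lipschitz in $\fa$. So by \eqref{eq:incr},
\[
	\big\|U_j^{-1}(B_jD_l\hat Y_j)U_j-\tilde d_{j,l}\big\|\lesssim(1+|j-l|)\,2^{-|j-l|/8}\,\Gamma_l\sum_{|i-l|\le|j-l|+1}\delta_i .
\]
By the Cauchy--Schwarz inequality the right-hand side is almost surely summable over $j$ and $l$. Below, $(s_k)$ denotes an almost surely summable sequence which does not depend on $\lambda$ and may change from line to line. The vectors $\tilde c_k=U_k^{-1}c_k$ satisfy
\[
	\tilde c_{k+1}=\Big(\Id+\sum_l\tilde d_{k,l}\Big)\tilde c_k+O\big((\vartheta_k+s_k)|c_k|\big).
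\]
Define
\[
	\Delta_k=\sum_jd_{j,k},\qquad\tilde\Delta_k=U_{k+1}^{-1}\Delta_kU_{k+1},\qquad
	G_k=\sum_{j<k\le l}\tilde d_{j,l}-\sum_{l<k\le j}\tilde d_{j,l}.
\]
Then $G_{k+1}-G_k=\sum_l\tilde d_{k,l}-\tilde\Delta_k$. The norms of $G_k$, $\Delta_k$ and $\sum_l\tilde d_{k,l}$ are $O(\sum_l2^{-|k-l|/8}\Gamma_l)$, which is square summable in $k$. Hence for large $k$ the vectors $w_k=(\Id-G_k)\tilde c_k$ satisfy $|w_k|\asymp|c_k|\asymp|c_{k+1}|$ and $w_{k+1}=(\Id+\tilde\Delta_k)w_k+O((\vartheta_k+s_k)|c_k|)$. Read backwards, this is
\begin{equation}\label{eq:back}
	w_k=(\Id-\tilde\Delta_k)w_{k+1}+O\big((\vartheta_k+s_k)|w_{k+1}|\big).
\end{equation}

The matrix $\Delta_k$ is $\calF_k$-measurable and $E_{k+1}\Delta_k=0$. By \eqref{eq:reg}, $\|\Delta_k\|\le\gamma_k$, where $\gamma_k$ is a non-random multiple of $(E_{k+1}\Gamma_k^2)^{1/2}$. Fix $t>0$ with $25\nu t^2\le\frac1{32}$ and $t\le\frac1{15}$. We multiply $\Delta_k$ and $\tilde\Delta_k$ by the indicator of the event $\sum_{i\ge k}\gamma_i^2\le t^2$, which belongs to $\calF_{k+1}$ and does not depend on $\lambda$. Almost surely this changes nothing for large $k$, so \eqref{eq:back} holds for $k\ge j_1$. From now on $\sum_k\|\Delta_k\|^2\le t^2$ everywhere. Put
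\[
	T(k,l)=(\Id-\tilde\Delta_k)\cdots(\Id-\tilde\Delta_{l-1}).
\]

Fix $n$ and $\lambda$. For $k<n$, the matrix $U_n\tilde\Delta_kU_n^{-1}$ is the conjugate of $\Delta_k$ by the $\calF_{k+1}$-measurable unitary $Z_{n-1}\cdots Z_{k+1}$. Therefore, for $l\le n$, the sequence $U_nT(k,l)U_n^{-1}$ is a martingale as $k$ decreases from $l$ to $0$. Define stopping times by $n_0=n$ and
\[
	n_{i+1}=\max\big\{k<n_i:\|T(k,n_i)-\Id\|>\tfrac14\big\}
\]
as long as this set is non-empty. Let $N=N_n(\lambda)$ be the last index for which $n_N$ is defined. The martingale started at $n_i$ and stopped at $n_{i+1}$ has orthogonal increments of Hilbert--Schmidt norm at most $\frac54\sqrt\nu\|\Delta_k\|$. By Chebyshev's inequality, given $\calF_{n_i}$, the time $n_{i+1}$ is defined with probability at most $25\nu t^2\le\frac1{32}$. Thus $\PP(N\ge i)\le32^{-i}$, and $\calG_n=2^{N+1}$ satisfies $\EE\,\calG_n(\lambda)^4\le32$. Fubini's theorem and Fatou's lemma give the integral bound in (i).

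The stopping times cut $[0,n]$ into at most $N+1$ closed intervals. On the one with right endpoint $n_i$ we have $\|T(k,n_i)-\Id\|\le\frac14+\frac54t\le\frac13$. Hence $\|T(k,l)\|\le2$ whenever $k\le l$ lie in the same interval. For such $k,l\ge j_1$, variation of constants in \eqref{eq:back} and Gronwall's inequality give
\[
	|w_k|\le2\exp\Big(C\sum_{k\le j<l}(\vartheta_j+s_j)\Big)|w_l|.
\]
Multiplying at most $N+1$ of these inequalities, we obtain (i).

For (ii), let $0<\theta\le\frac14$. The same stopping argument shows that $\max_{m\le k\le n}\|T(k,n)-\Id\|>\theta$ with probability at most $2\nu\theta^{-2}\sum_{k\ge m}\EE\gamma_k^2$. Since $T(k,l)=T(k,n)T(l,n)^{-1}$,
\[
	\PP\Big(\max_{m\le k\le l\le n}\|T(k,l)-\Id\|>3\theta\Big)\le2\nu\theta^{-2}\sum_{k\ge m}\EE\gamma_k^2 .
\]
Letting $n\to\infty$ and then $m\to\infty$, we see that $\sup_{m\le k\le l}\|T(k,l)-\Id\|\to0$ almost surely. Then \eqref{eq:back} gives $|w_k-w_l|\le o(1)|w_l|$ as $k\to\infty$, uniformly in $l\ge k$. So $(w_k)$ converges to a non-zero vector, and $(\tilde c_k)$ has the same limit.
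\end{proof}

\section{The spectrum}\label{sec:8}
In this section we prove Theorem~\ref{thm:A}. We cover $\RR\setminus\calT$ by the interiors of countably many intervals $K$ from Proposition~\ref{prop:frame}. These intervals are not random. So for almost every realization the results of Section~\ref{sec:6} and Theorem~\ref{thm:lev}(i) hold for all of them. We fix such a realization.

\begin{theorem}\label{thm:ac}
If $K'\subset K$ is a compact interval without trapped points, then $H$ has no singular spectrum in the interior of $K'$.
\end{theorem}
\begin{proof}
Fix $x_0\in\ZZ^d$ and let $\mathbf 1_{x_0}$ be its indicator. For $\lambda\in K'$ and large $n$, put
\[
	z=\lambda+i/n,\qquad u=(H-z)^{-1}\mathbf 1_{x_0},\qquad m(z)=\rho(x_0)u(x_0).
\]
Then $m$ is the Cauchy transform of the spectral measure $\mu$ of $\mathbf 1_{x_0}$, and $\Im m(z)\asymp n^{-1}\|u\|^2$. By \eqref{eq:cacc} the norms $\|u\|_k$ are bounded in $k$. We apply Theorem~\ref{thm:red} with $\calN=\emptyset$, $f=\rho\mathbf 1_{x_0}$ and $j_0\ge j_1$, so that $M$ does not depend on $z$. By \eqref{eq:apriori} at $j=j_0$,
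\[
	|m(z)|\lesssim|c_{j_0}|+M .
\]
Suppose that $|c_{j_0}|\ge M$. Then \eqref{eq:rec} holds for $j\ge j_0$, and $\sum_{j<n}\vartheta_j\lesssim1$ because $y=1/n$. By Theorem~\ref{thm:lev}(i), for $n\ge2j_0$,
\[
	|c_{j_0}|^2\lesssim\calG_n(\lambda)^2\,\frac1n\sum_{j=j_0}^n|c_j|^2
	\lesssim\calG_n(\lambda)^2\,\frac{\|u\|^2}n\lesssim\calG_n(\lambda)^2|m(z)|\lesssim\calG_n(\lambda)^2|c_{j_0}|.
\]
Thus in either case $|m(\lambda+i/n)|\lesssim\calG_n(\lambda)^2$. Along a subsequence, the functions $\pi^{-1}\Im m(\cdot+i/n)$ are therefore bounded in $L^2(K')$. They converge weakly to $\mu$, so $\mu$ is absolutely continuous in the interior of $K'$. Since $x_0$ is arbitrary, the theorem follows.
\end{proof}

\begin{proposition}\label{prop:ess}
We have $\sEss(H)=[\lambda_0,\infty)$.
\end{proposition}
\begin{proof}
If $\lambda<\lambda_0$, then $\nu=0$. Squaring \eqref{eq:apriori} and summing over $j\ge j_0$, we get $\|u\|\lesssim\|(H-\lambda)u\|+\|u\|_{\ell^2(\calN')}$ on the domain of $H$, for some finite set $\calN'$. So there is no singular Weyl sequence at $\lambda$.

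Let $\lambda\in(\lambda_0,\infty)\setminus\calT$. Take $\tilde u_n$ from Lemma~\ref{lem:quasi} with $\fa=\bar\fa$, $|c|=1$ and $\theta_k=\theta(k/n)$, where $\theta\in C_c^\infty(1,2)$ is non-zero and $|\theta|\le1$. By \eqref{eq:zero}, $|\calC(\bar\fa,\lambda)\tilde u_n^{(k)}|=|\theta_k|+o(1)$ uniformly in $k$, hence $\|\tilde u_n\|^2\gtrsim n$. On the other hand, by a partition of unity and the lemma,
\[
	\big\|(H+1)^{-1/2}(H-\lambda)\tilde u_n\big\|^2\lesssim\sum_l\big(\|(L-\lambda\rho)\tilde u_n\|_l^*\big)^2=o(n).
\]
Thus $\lambda\in\sigma(H)$. Consequently $\sigma(H)$ contains $[\lambda_0,\infty)$, and so does $\sEss(H)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Theorem~\ref{thm:ac}, the singular part of $H$ is carried by $\calT$ together with the trapped points. By Proposition~\ref{prop:apriori} each $K$ contains finitely many of the latter. Hence $\sSC(H)=\emptyset$, and the eigenvalues can accumulate only in $\calT$. The closure of the set of eigenvalues is then countable, so Proposition~\ref{prop:ess} forces $\sAC(H)=[\lambda_0,\infty)$.
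\end{proof}

\section{Generalized eigenvectors and the Christoffel--Darboux kernel}\label{sec:9}
In this section we apply Theorem~\ref{thm:red} with $y=0$ and $f=0$.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Take $\lambda_1=\lambda$. By \eqref{eq:cacc}, the solution $u$ satisfies the growth hypothesis of Theorem~\ref{thm:red}. If $|c_j|<2^{-\alpha j/2}M$ for all $j\ge j_0$, then \eqref{eq:approx} gives
\begin{equation}\label{eq:decay}
	\|u\|_j\lesssim2^{-\alpha j/2}M,
\end{equation}
so $u\in\ell^2$. Otherwise \eqref{eq:rec} and Theorem~\ref{thm:lev}(ii) show that $U_j^{-1}c_j\to w\ne0$. The matrices $U_j$ are unitary and block diagonal with respect to $\CC^\nu=\bigoplus\CC^{\nu_s}$. So the components satisfy $|c_j^s|\to|w^s|$.

Let $\bar\Psi$ and $\bar Z$ be the values of $\Psi$ and $Z$ at $(\bar\fa,\lambda)$. We have $c_{j+1}-\bar Zc_j\to0$. Together with \eqref{eq:zero} and \eqref{eq:approx} this gives $u^{(j)}-\bar\Psi c_j\to0$ in $L^2_{\mathrm{loc}}(\RR^d\setminus\{0\})$. By \eqref{eq:weak}, the bounded functions $\rho(\lfloor2^jX\rfloor)$ converge weakly to $\bar\rho$. The function $\bar\Psi c_j$ has the form \eqref{eq:bloch}, and the normalization of the flux means that $\bar\rho|\beta_s'(\xi_s)|\,\|h_s\|^2=|c_j^s|^2$. Hence for fixed $N$, as $j\to\infty$,
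\begin{align*}
	\sum_{2^j\le|x|<2^{j+N}}\rho(x)|u(x)|^2&=\bar\rho\int_{1\le|X|\le2^N}|\bar\Psi c_j|^2\ud X+o(1)\\
	&=N\log2\sum_s\frac{|w^s|^2}{|\beta_s'(\xi_s)|}+O(1)+o(1).
\end{align*}
The term $O(1)$ comes from products with different frequencies $\xi_s$ and is uniform in $N$. Summing over consecutive windows and then letting $N\to\infty$, we find that the limit in the theorem equals $\sum_s|w^s|^2/|\beta_s'(\xi_s)|>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
For $d=1$ the minimum in \eqref{eq:hom} is a harmonic mean, so $\bar A^{-1}=\EE[\omega(0)^{-1}]$. The only branch is $\bar A(\xi^2+\frac14)/\bar\rho$. This gives the formula for $\lambda_0$ and shows that $\calT=\{\lambda_0\}$.

We delete the edge $\{-1,0\}$, so that $-J$ is unitarily equivalent to a direct summand of $H$. In the proof of Proposition~\ref{prop:ess} we may choose $\Psi c$ vanishing for $X<0$. Hence $\sEss(-J)=[\lambda_0,\infty)$.

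Let $K\subset(\lambda_0,\infty)$, $\lambda\in K$, and let $u\ne0$ solve $Lu=\lambda\rho u$. As $n\to\pm\infty$, the vector $\big(u(n),\,n\,\omega(n-1)\nabla u(n-1)\big)$ is multiplied at each step by a matrix $\Id+O(1/|n|)$, uniformly on $K$. So there is a non-random $C_K$ such that $2^{-C_Kk}\le\|u\|_k\le2^{C_Kk}$ for all large $k$. Proposition~\ref{prop:frame} allows us to take $\alpha>2C_K$. Then there are no trapped points, and Theorem~\ref{thm:ac} shows that $-J$ is purely absolutely continuous on $(\lambda_0,\infty)$.

With this $\alpha$, every non-zero solution satisfies the growth hypothesis of Theorem~\ref{thm:red}, and none satisfies \eqref{eq:decay}. Apply the preceding proof to $u(n)=p_n(-\lambda)/\sqrt{\rho(n)}$, extended by zero to $n<0$. It gives the asserted limit almost surely for each $\lambda>\lambda_0$. Fubini's theorem completes the proof.
\end{proof}

\section{Other growth exponents}\label{sec:10}
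In this section we prove Theorem~\ref{thm:D}. We use the following theorem of Damanik, Fillman and Gorodetski \cite[Theorem 1.1]{DFG}. There is a uniform limit $W$ of continuous periodic functions on $\RR$ such that the spectrum of $-\Delta+\sum_iW(X_i)$ in $L^2(\RR^d)$ has Lebesgue measure zero.

\begin{lemma}\label{lem:gaps}
There are a limit-periodic $\rho:\ZZ^d\to[\Lambda^{-1},\Lambda]$ and positive numbers $t_n\to0$ such that
\begin{equation}\label{eq:gap}
	\|(\nabla^*\nabla-t_n\rho)u\|\ge\tfrac12t_n^{1+1/n}\|u\|,\qquad u\in\ell^2(\ZZ^d).
\end{equation}
The same inequality holds for every element of the hull.
\end{lemma}
\begin{proof}
Let $\tau>0$. Choose a large energy outside the spectrum of the operator above, approximate $W$ by a periodic function, and rescale. We obtain a continuous $\ZZ^d$-periodic $V$ and $\lambda_*>0$ with $\|V\|_\infty\le\tau\lambda_*$ and $\lambda_*\notin\sigma(-\Delta+V)$.

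Let $\rho'$ be a positive periodic function on $\ZZ^d$ with mean $\bar\rho'$. For a multiple $M$ of its period put
\[
	\rho''(x)=\rho'(x)-\frac{\bar\rho'}{\lambda_*}V(x/M),\qquad t=\frac{\lambda_*}{\bar\rho'M^2}.
\]
Then $\|\rho''-\rho'\|_\infty\le\tau\bar\rho'$, and
\[
	M^2(\nabla^*\nabla-t\rho'')=M^2\nabla^*\nabla+V(x/M)-\lambda_*\rho'/\bar\rho' .
\]
The spectrum of this periodic operator stays away from zero as $M\to\infty$. Otherwise there would be Bloch eigenfunctions with eigenvalues tending to zero. Rescaled to the unit cell and normalized, they have bounded difference quotients in $L^2_{\mathrm{loc}}$. So a subsequence converges in $L^2_{\mathrm{loc}}$ to a non-zero Bloch function. Since $\rho'(\lfloor MX\rfloor)\to\bar\rho'$ weakly, the limit solves $(-\Delta+V-\lambda_*)v=0$, which is impossible. Hence there is $\theta>0$ such that $\|(\nabla^*\nabla-t\rho'')u\|\ge\theta t\|u\|$ for all large $M$.

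We iterate this step, starting from $\rho'\equiv1$. At the $n$th step we obtain $\theta_n$ and then take $M$ so large that $t_n\le\min\{\theta_n^n,1/n\}$. We choose the numbers $\tau$ so small that all values stay in $[\Lambda^{-1},\Lambda]$ and that the changes made after the $n$th step add up to at most $\theta_n/2$. The limit satisfies \eqref{eq:gap}, and this inequality is preserved by translations and uniform limits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $\kappa>2$. Hardy's inequality $\int|X|^{\kappa-2}|v|^2\lesssim\int|X|^\kappa|\partial v|^2$, applied to the multilinear interpolation of a finitely supported $u$, gives
\[
	\sum_x(1+|x|)^{\kappa-2}|u(x)|^2\lesssim\sprod{L_\kappa u}{u}.
\]
So the form domain is compactly embedded in $\ell^2$, and $\sEss(H_\kappa)=\emptyset$.

Now let $0<\kappa<2$ and $\omega\equiv\Id$, and let $\rho$ satisfy \eqref{eq:gap}. By the eigenfunction expansion theorem \cite{Ber}, the spectral measures are carried by the set of $\lambda\ge0$ for which $L_\kappa u=\lambda\rho u$ has a non-zero polynomially bounded solution. Fix such $\lambda>0$ and $u$, and fix $\gamma\in(\kappa/2,1)$. For $t=t_n$ put $r=(\lambda/t)^{1/\kappa}$, so that $(r^{-\kappa}L_\kappa-t\rho)u=0$.

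Let $|w|_+^2=\|\nabla w\|^2+t\|w\|^2$, and let $|\cdot|_-$ be the dual norm. The form of $\nabla^*\nabla-t\rho+2\Lambda t$ is comparable with $|\cdot|_+^2$. So \eqref{eq:gap} and the spectral theorem give
\[
	|w|_+\le r^{o(1)}|(\nabla^*\nabla-t\rho)w|_-\qquad(n\to\infty).
\]
If $w$ is supported in the shell $\big||x|-r\big|\le r^\gamma$, then $|(r^{-\kappa}L_\kappa-\nabla^*\nabla)w|_-\lesssim r^{\gamma-1}|w|_+$. For such $w$ we may therefore replace $\nabla^*\nabla$ by $r^{-\kappa}L_\kappa$ in the last display.

Take $w=\chi u$, where $\chi$ is a cutoff supported in this shell with $|\nabla\chi|\lesssim r^{-\gamma}$. If $\chi'=1$ on the support of $\chi$ and its neighbors, then
\[
	|(r^{-\kappa}L_\kappa-t\rho)(\chi u)|_-=r^{-\kappa}|(L_\kappa\chi-\chi L_\kappa)u|_-\lesssim r^{-\gamma}t^{-1/2}|\chi'u|_+ .
\]
Hence $|\chi u|_+\le r^{\kappa/2-\gamma+o(1)}|\chi'u|_+$. We iterate this with any fixed number of nested cutoffs and use the polynomial bound on $u$. It follows that, for every $N$, we have $u=O(r^{-N})$ on $\big||x|-r\big|\le r^\gamma/2$.

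Let $H^R$ be the restriction of $H_\kappa$ to the ball $|x|\le R$, $R\in\NN$. For $R=\lfloor r\rfloor$ the restriction of $u$ is an approximate eigenvector of $H^R$ whose norm is bounded below. Thus, for every $N$, we have $\operatorname{dist}(\lambda,\sigma(H^R))\le R^{-N}$ for infinitely many $R$. The matrix $H^R$ has $O(R^d)$ eigenvalues, so the set of such $\lambda$ has Hausdorff dimension at most $(d+1)/N$. Since $N$ is arbitrary, the dimension is zero.
\end{proof}

\section{Examples}\label{sec:11}
\subsection{Jacobi matrices}
In the next two examples $\rho\equiv1$, so that
\[
	a_n=(n+1)^2\omega(n),\qquad b_n=-a_{n-1}-a_n .
\]

\begin{example}
Let $\omega(n)$ be independent and equal to $1$ or $3$ with probability $\frac12$. Then almost surely $\sEss(J)=(-\infty,-\frac38]$, and $J$ is purely absolutely continuous on $(-\infty,-\frac38)$. The same is true for every ergodic sequence with this one-site distribution.
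\end{example}

\begin{example}
Let $F:\RR/\ZZ\to[\Lambda^{-1},\Lambda]$ be measurable, let $\vartheta$ be irrational, and put $\omega(n)=F(\theta+n\vartheta)$. For almost every $\theta$, Theorem~\ref{thm:B} applies with $\lambda_0^{-1}=4\int_0^1F(\theta')^{-1}\ud\theta'$. This covers Liouville frequencies as well as Sturmian sequences.
\end{example}

\subsection{Higher dimensions}
\begin{example}
Let $d\ge2$, and suppose that the law of the conductances is invariant under the symmetries of the lattice, for instance that they are independent and identically distributed. Then $\bar A=\bar a\Id$. By \eqref{eq:fiber} the branches are $\frac{\bar a}{\bar\rho}\big(\xi^2+\frac{d^2}4+\ell(\ell+d-2)\big)$, $\ell\in\NN_0$. Hence almost surely
\[
	\sAC(H_2)=\Big[\frac{d^2\bar a}{4\bar\rho},\infty\Big),\qquad\sSC(H_2)=\emptyset,
\]
and eigenvalues can accumulate only at the points $\frac{\bar a}{\bar\rho}\big(\frac{d^2}4+\ell(\ell+d-2)\big)$.
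\end{example}

\end{document}
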